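\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\1}{\mathbf 1}
\newcommand{\bu}{\mathbf u}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ker}{Ker}
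\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Inverse spectral problem for block Hankel operators]{The inverse spectral problem for block Hankel operators and action--angle variables for half-wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse spectral problem for compact Hankel operators with $m\times n$ matrix entries, with no restriction on multiplicities. The spectral data are the singular values of $m+n$ truncations of the operator, together with one rational inner matrix function for each singular value. We describe the set of these data explicitly and prove that the spectral map is a bijection onto it. The case $m=n=1$ is the theorem of G\'erard and Grellier.

We also solve the problem for symbols whose values are orthogonal projections, that is, for VMO loops in Grassmannians.

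The two transforms linearize the matrix Szeg\H{o} equation and the half-wave maps equation, and give action--angle variables for both. In particular, a VMO map from the circle to the sphere is encoded by a discrete set of velocities $v\in(-1,1)$ with a finite Blaschke product attached to each, and the half-wave maps flow rotates each Blaschke product with its own velocity.
\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Notation}

Hilbert spaces are complex and separable. A vector $p$ is also regarded as an operator defined on $\C$, so that $p^*x=\la x,p\ra$. Likewise, a row $(p_1,\dots,p_d)$ of vectors is an operator defined on $\C^d$.
\begin{itemize}
\item[$\pr_E$] the orthogonal projection onto $E$;
\item[$\delta_j$] the standard basis vectors of $\C^d$;
\item[$\Pi$] the projection of $L^2(\C^d)=L^2(\T;\C^d)$ onto the Hardy space $H^2(\C^d)\cong\ell^2(\Z_+;\C^d)$;
\item[$S$, $\iota$] the shift in $H^2(\C^d)$ and the embedding of the constants, so that $I-SS^*=\iota\iota^*$;
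\item[$|D|$] the Fourier multiplier $\wh f(k)\mapsto |k|\wh f(k)$;
\item[$\1$] the indicator of a set or of a condition.
\end{itemize}
The measure on $\T$ is normalized, and $\|\cdot\|_2$ is the Hilbert--Schmidt norm.

\section{Introduction}

\subsection{Block Hankel operators}
A block Hankel operator is a bounded operator $\Gamma:H^2(\C^n)\to H^2(\C^m)$ of the form
\[
\Gamma=(\gamma_{j+k})_{j,k\ge0},\qquad \gamma_k\in\C^{m\times n}.
\]
Equivalently, $\Gamma S=S^*\Gamma$. Its symbol is $U(z)=\sum_{k\ge 0}\gamma_kz^k$. The norm of $\Gamma$ is equivalent to the BMOA norm of $U$. The operator is compact, Hilbert--Schmidt, or of finite rank exactly when $U$ is in VMOA, in the Sobolev space $H^{1/2}$, or rational, respectively; see \cite{Pe}.

The inverse spectral problem goes back to a question of Khrushchev and Peller \cite{KP} about stationary processes. Treil \cite{Tr} described the moduli of Hankel operators up to unitary equivalence, and Megretskii, Peller and Treil \cite{MPT} described the self-adjoint Hankel operators. In these problems the solution is far from unique.

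G\'erard and Grellier \cite{GG12,GG17} found complete spectral data for compact scalar Hankel operators. The data are the singular values of $\Gamma$ and $\Gamma S$, with a finite Blaschke product attached to each. Their spectral map is a bijection and linearizes the cubic Szeg\H{o} equation. Liang and Treil \cite{LT} reduced the general scalar problem to the asymptotic stability of a contraction, and in this way gave a new proof in the compact case. Without compactness the spectral map is not surjective \cite{GPT}.

This theory depends on the symmetry of the matrix of $\Gamma$, and on the fact that $\Gamma$ and $\Gamma S$ differ by a single row. Both properties fail for block operators, and two spectra are no longer enough. Indeed, operators of rank $N$ depend on $2N(m+n)$ real parameters, while two simple spectra with phases provide only $4N$.

The block problem is the one posed by linear systems with several inputs and outputs. It is also the missing part in the theory of two integrable equations. The first is the matrix Szeg\H{o} equation \cite{Sun}
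\begin{equation}\label{e:Sz}
\ii\,\partial_tU=\Pi(UU^*U).
\end{equation}
The second is the half-wave maps equation \cite{ZS,LS,GL18,GL26}
\begin{equation}\label{e:HWM}
\ii\,\partial_tP=[P,|D|P],\qquad P=P^*=P^2 .
\end{equation}
For $2\times2$ matrices of rank one we can write $P=\frac12(I+\bu\cdot\sigma)$, where $\sigma$ is the triple of Pauli matrices. Then \eqref{e:HWM} becomes $\partial_t\bu=\bu\times|D|\bu$ for a map $\bu:\T\to\mathbb S^2$. Here there is a further difficulty: the symbol built from the spectral data must satisfy a nonlinear constraint at almost every point.

\subsection{What is proved here}
Delete the first $n$ scalar columns of $\Gamma$ one at a time, and separately do the same with the first $m$ rows. Both procedures end with the matrix of $\Gamma S$, so we get a cycle of $m+n$ operators in which neighbors have interlacing singular values. If the interlacing is strict, each singular value carries one angle, and the singular values and angles form free and complete data. In general the angles are replaced by rational inner matrix functions. Theorem \ref{t:A} gives the resulting bijection for all compact block Hankel operators.

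Theorem \ref{t:B} gives a bijection of the same kind for all projection-valued symbols in VMO. In Section \ref{s:flows} we show that both equations become linear in the spectral data, and that the eigenvalues and the angles are canonically conjugate.

\section{Preliminaries}

\subsection{Rank one perturbations}
Throughout the paper $\Delta$ is one of the intervals $(0,\infty)$ and $(0,1)$. We call a bounded self-adjoint operator $Q$ \emph{discrete} if its spectrum lies in $\overline\Delta$ and it has no essential spectrum in $\Delta$. For $\Delta=(0,\infty)$ this means that $Q\ge0$ is compact. For $\Delta=(0,1)$ it means that $0\le Q\le I$ and $Q-Q^2$ is compact. The spectrum of a discrete operator is countable, so its eigenspaces span the whole space.

A \emph{band set} is a bounded, possibly empty, union $\Omega\subset\Delta$ of open intervals $(\mu_k,\lambda_k)$ with disjoint closures, whose endpoints do not accumulate in $\Delta$. It records two strictly interlacing sequences. Put
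\[
\Phi_\Omega(\zeta):=\exp\int_\Omega\frac{\dd t}{\zeta-t}=\prod_k\frac{\zeta-\mu_k}{\zeta-\lambda_k}.
\]
We need the following form of the abstract Borg theorem, cf.\ \cite{LT}. It is essentially classical, and a proof is given in the Appendix.

\begin{thm}\label{t:Borg}
\begin{enumerate}
\item For every band set $\Omega$ there are unique positive measures $\rho_\Omega$, $\rho'_\Omega$ such that
\begin{equation}\label{e:rho}
\Phi_\Omega(\zeta)=1+\int\frac{\dd\rho_\Omega(t)}{\zeta-t},\qquad
\frac1{\Phi_\Omega(\zeta)}=1-\int\frac{\dd\rho'_\Omega(t)}{\zeta-t}.
\end{equation}
They are purely atomic measures on $\overline\Delta$ of mass $|\Omega|$. Inside $\Delta$, the atoms of $\rho_\Omega$ are the points $\lambda_k$ and the atoms of $\rho'_\Omega$ are the points $\mu_k$. Moreover $\rho_\Omega(\{0\})=0$, and $\rho'_\Omega(\{1\})=0$ if $\Delta=(0,1)$.
\item If $Q$ and $Q'=Q-pp^*$ are discrete, then there is a unique band set $\Omega$ such that $\rho_\Omega$ and $\rho'_\Omega$ are the spectral measures of $p$ for $Q$ and $Q'$.
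\item If one of $Q$, $Q'$ is discrete, and the spectral measure of $p$ for it is the corresponding one of $\rho_\Omega$, $\rho'_\Omega$, then both operators are discrete and their band set is $\Omega$.
\end{enumerate}
\end{thm}

\begin{lm}\label{l:eig}
In the situation of \textup{(ii)}, let $E=\Ker(Q-s)$ and $E'=\Ker(Q'-s)$. If $s$ is an atom of $\rho_\Omega$, then $E=E'\oplus\C\pr_Ep$. If $s$ is an atom of $\rho'_\Omega$, then $E'=E\oplus\C\pr_{E'}p$. Otherwise $E=E'$.
\end{lm}

\begin{proof}
The vector $p$ generates the same cyclic subspace for $Q$ and $Q'$, and the two operators agree on its orthogonal complement. Inside the cyclic subspace the eigenspaces are spanned by $\pr_Ep$ and $\pr_{E'}p$. At most one of these vectors is non-zero, because $\rho_\Omega$ and $\rho'_\Omega$ have no common atoms.
\end{proof}

\subsection{Unitary colligations}\label{s:coll}
Let $\cI$, $\cO$ be disjoint finite sets of integers, and let
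\[
W=\begin{pmatrix}A&B\\ C&D\end{pmatrix}:E\oplus\C^{\cI}\to E'\oplus\C^{\cO}
\]
be unitary. We call $D$, and also $W$, \emph{causal} if $D_{jl}=0$ whenever $j<l$.

Suppose that $E'=E$ is finite-dimensional. We call $W$ \emph{minimal} if $A$ has no eigenvalue on $\T$. In that case the transfer function
\[
\Theta(z)=D+zC(I-zA)^{-1}B
\]
is \emph{rational inner}: it is rational, analytic in the closed disc, and unitary on $\T$. Conversely, every rational inner function is the transfer function of a minimal unitary $W$. This $W$ is unique up to a unitary change of $E$, and $\dim E=\deg\det\Theta$. See \cite{Br} or \cite[Ch.~VI]{SNF}. Constant unitary matrices are allowed, and correspond to $E=\{0\}$.

\section{Spectral data}

\subsection{Chains}\label{s:chains}
Fix signs $\eps_1,\dots,\eps_d\in\{\pm1\}$. A \emph{chain} consists of vectors $p_1,\dots,p_d$ and discrete operators $Q_0,\dots,Q_d$ such that
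\[
Q_i=Q_{i-1}-\eps_i\,p_ip_i^* .
\]
The $i$th step has a band set $\Omega_i$. Let $\rho_i^{\rm out}$ and $\rho_i^{\rm in}$ be the spectral measures of $p_i$ for $Q_{i-1}$ and $Q_i$. They equal $\rho_{\Omega_i},\rho'_{\Omega_i}$ if $\eps_i=1$, and $\rho'_{\Omega_i},\rho_{\Omega_i}$ if $\eps_i=-1$. For $s\in\overline\Delta$ define the disjoint sets of \emph{inputs} and \emph{outputs}
\[
\cI(s)=\{i:\rho^{\rm in}_i(\{s\})>0\},\qquad \cO(s)=\{i:\rho_i^{\rm out}(\{s\})>0\}.
\]
These sets depend only on the signs and the band sets. For $s\in\Delta$, the index $i$ is an input if $\eps_i\1_{\Omega_i}$ jumps up at $s$, and an output if it jumps down.

Let $E_i(s)=\Ker(Q_i-s)$. By Lemma \ref{l:eig},
\begin{equation}\label{e:E}
\begin{aligned}
E_i(s)&=E_{i-1}(s)\oplus\C e_i(s)&&\text{if } i\in\cI(s),\\
E_{i-1}(s)&=E_i(s)\oplus\C e_i(s)&&\text{if } i\in\cO(s),
\end{aligned}
\end{equation}
where $e_i(s)$ is the normalized projection of $p_i$ onto the larger space. For all other $i$ the two spaces coincide.

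So each $s$ carries a linear system. Given $x_0\in E_0(s)$ and $\xi\in\C^{\cI(s)}$, define $x_i\in E_i(s)$ and $\eta\in\C^{\cO(s)}$ by
\begin{equation}\label{e:sys}
x_i=\begin{cases}
x_{i-1}+\xi_ie_i(s),& i\in\cI(s),\\
x_{i-1}-\eta_ie_i(s),\quad \eta_i:=e_i(s)^*x_{i-1},& i\in\cO(s),\\
x_{i-1}&\text{otherwise.}
\end{cases}
\end{equation}
The map $W_s^\circ:(x_0,\xi)\mapsto(x_d,\eta)$ is unitary and causal.

A \emph{closed chain} is a chain together with unitary operators $F_s:E_d(s)\to E_0(s)$, $s\in\Delta$. For a closed chain put $W_s=(F_s\oplus I)W_s^\circ$. The upper left corner of $W_s$ is
\[
A_s=F_s\pr_{E_d(s)}\cdots\pr_{E_1(s)}\big|_{E_0(s)} .
\]
We have $\|A_sx\|=\|x\|$ exactly when $x$ lies in all $E_i(s)$, that is, when $x$ is orthogonal to all $p_i$. We call the closed chain \emph{minimal} if all $W_s$, $s\in\Delta$, are minimal. Equivalently,
\begin{equation}\label{e:min}
\text{no $F_s$, $s\in\Delta$, has an eigenvector orthogonal to $p_1,\dots,p_d$.}
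\end{equation}

\subsection{The set of spectral data}

\begin{defin}\label{d:data}
A \emph{spectral datum} of type $(\Delta,\eps)$ consists of:
\begin{enumerate}
\item band sets $\Omega_1,\dots,\Omega_d$ such that $\sum_i\eps_i\1_{\Omega_i}$ equals a constant $\kappa$ a.e.\ on $\Delta$;
\item for each $s$ in $\Sigma:=\Delta\cap\bigcup_i\partial\Omega_i$, a rational inner function $\Theta_s(z):\C^{\cI(s)}\to\C^{\cO(s)}$ such that $\Theta_s(0)$ is causal.
\end{enumerate}
\end{defin}

Condition (i) says exactly that $|\cI(s)|=|\cO(s)|$ for all $s\in\Delta$. Hence a minimal closed chain has a spectral datum, with $\Theta_s$ the transfer function of $W_s$. The multiplicities are
\begin{equation}\label{e:mult}
\dim E_i(s)=\deg\det\Theta_s+\bigl|\cI(s)\cap[1,i]\bigr|-\bigl|\cO(s)\cap[1,i]\bigr|,\qquad s\in\Sigma .
\end{equation}
For $s\in\Delta\setminus\Sigma$ the operator $A_s$ is unitary, so minimality forces $E_i(s)=\{0\}$.

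\subsection{Spectral data for block Hankel operators}\label{s:SDH}
Here $\Delta=(0,\infty)$, $d=m+n$, and
\begin{equation}\label{e:signs}
\eps_1=\dots=\eps_n=-1,\qquad \eps_{n+1}=\dots=\eps_d=1 .
\end{equation}
A \emph{quadruple} consists of operators $R,K$ on a space $\cH$, $b:\C^n\to\cH$ and $c:\cH\to\C^m$, such that $R\ge0$ is compact and injective and
\begin{equation}\label{e:quad}
KK^*+bb^*=R^2=K^*K+c^*c .
\end{equation}
It defines a closed chain by
\[
Q_0=KK^*,\qquad (p_1,\dots,p_d)=(b\delta_n,\dots,b\delta_1,c^*\delta_1,\dots,c^*\delta_m),\qquad F_s=s^{-1/2}K\big|_{E_d(s)} .
\]
Here $Q_n=R^2$ and $Q_d=K^*K$. Conversely, every closed chain with $\Ker Q_n=\{0\}$ comes from exactly one quadruple, with $K=\sum_{s>0}s^{1/2}F_s\pr_{E_d(s)}$.

Let $\Gamma$ be a compact block Hankel operator. The space $\cH=\overline{\Ran}\,\Gamma$ is $S^*$-invariant. Put
\begin{equation}\label{e:quadH}
R=(\Gamma\Gamma^*)^{1/2}\big|_{\cH},\qquad K=S^*R,\qquad b=\Gamma\iota,\qquad c=\iota^*R .
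\end{equation}
Then \eqref{e:quad} follows from $SS^*+\iota\iota^*=I$ and $S^*\Gamma\Gamma^*S=\Gamma SS^*\Gamma^*$. A vector violating \eqref{e:min} would be an eigenvector of $S^*$ with a unimodular eigenvalue, so the chain is minimal. Its datum is \emph{the spectral datum of} $\Gamma$.

For $i\le n$ let $\Gamma^{(i)}$ be $\Gamma$ with the first $n-i$ scalar columns deleted. For $i\ge n$ let it be $\Gamma$ with the first $i-n$ scalar rows deleted. The non-zero eigenvalues of $Q_i$ are the squares of the non-zero singular values of $\Gamma^{(i)}$. Note that $\Gamma^{(n)}=\Gamma$ and $\Gamma^{(0)}=\Gamma^{(d)}=\Gamma S$.

\subsection{Spectral data for projection-valued symbols}\label{s:SDL}
Here $\Delta=(0,1)$ and all $\eps_i=1$. Let $P$ be a measurable function on $\T$ whose values are orthogonal projections in $\C^d$, $d\ge2$. We also write $P$ for the multiplication operator in $L^2(\C^d)$. The block Hankel operator $\Gamma_P=(\wh P(j+k+1))_{j,k\ge0}$ is the matrix of $\Pi P(I-\Pi)$. Therefore
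\begin{equation}\label{e:TP}
\Gamma_P\Gamma_P^*=T_P-T_P^2,\qquad\text{where } T_P:=\Pi P\big|_{H^2(\C^d)} .
\end{equation}
We call $P$ a \emph{loop} if $P\in\mathrm{VMO}$. This is equivalent to compactness of $\Gamma_P$, and so to discreteness of $T_P$. The rank of a loop is an integer-valued VMO function, hence constant.

For a loop $P$ put
\[
\cH=PL^2(\C^d),\qquad Q_0=P\Pi\big|_{\cH},\qquad p_i=P\delta_i,\qquad Zf=zf\quad(f\in\cH).
\]
Off their kernels, $Q_0$ and $T_P$ are unitarily equivalent. The same is true for $Q_i$ and the matrix of $T_P$ with the first $i$ scalar rows and columns deleted. So we get a chain, and with $p=(p_1,\dots,p_d)$,
\begin{equation}\label{e:Z}
Q_d=Q_0-pp^*=ZQ_0Z^{-1}.
\end{equation}
We close the chain by $F_s=Z^{-1}|_{E_d(s)}$. It is minimal because $Z$ has no eigenvectors. Its datum is \emph{the spectral datum of} $P$.

We have $\kappa=\sum_i|\Omega_i|=\sum_i\|p_i\|^2=\int_\T\tr P$, so $\kappa$ is the rank of $P$. By \eqref{e:TP} and \eqref{e:mult}, the energy of the loop is
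\begin{equation}\label{e:energy}
\sum_{k\in\Z}|k|\,\|\wh P(k)\|_2^2=2\|\Gamma_P\|_2^2=2\sum_{s\in\Sigma}s(1-s)\deg\det\Theta_s .
\end{equation}

\section{The inverse spectral problem}

\subsection{Results}

\begin{thm}\label{t:A}
The map taking $\Gamma$ to its spectral datum is a bijection from the set of compact Hankel operators with $m\times n$ entries onto the set of all spectral data with $\Delta=(0,\infty)$ and signs \eqref{e:signs}.
\end{thm}

Band sets are bounded, so here $\kappa=0$. Thus the only relation between the band sets is $\1_{\Omega_1}+\dots+\1_{\Omega_n}=\1_{\Omega_{n+1}}+\dots+\1_{\Omega_{d}}$ a.e., and the functions $\Theta_s$ are independent of each other.

\begin{thm}\label{t:B}
The map taking $P$ to its spectral datum is a bijection from the set of loops of rank $\kappa$ in $\C^d$ onto the set of all spectral data with $\Delta=(0,1)$, all $\eps_i=1$, and $\1_{\Omega_1}+\dots+\1_{\Omega_d}=\kappa$ a.e.
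\end{thm}

For non-increasing sequences write $\mu\prec\lambda$ if $\lambda_k\ge\mu_k\ge\lambda_{k+1}$ for all $k$.

\begin{cor}\label{c:sv}
Let $\lambda^0,\dots,\lambda^d$ be non-increasing sequences tending to $0$, with $\lambda^0=\lambda^d$. They are the squared singular values of $\Gamma^{(0)},\dots,\Gamma^{(d)}$ for some compact block Hankel operator $\Gamma$ if and only if
\[
\lambda^0\prec\lambda^1\prec\dots\prec\lambda^n\succ\lambda^{n+1}\succ\dots\succ\lambda^d
\]
and no positive number occurs in all of them with the same non-zero multiplicity.
\end{cor}

\begin{prop}\label{p:ker}
In Theorem \ref{t:A}, $\Ker\Gamma=\{0\}$ if and only if
\[
\int_{\Omega_i}\frac{\dd t}t=\infty\quad\text{for all } i\le n,\qquad
\int_{(0,1)\setminus\Omega_i}\frac{\dd t}t=\infty\quad\text{for all } i>n .
\]
\end{prop}

\subsection{Concrete form of the data in simple cases}\label{s:simple}

\subsubsection*{Simple spectra}
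Call a datum \emph{simple} if, for every $i$, the operators $Q_{i-1}$ and $Q_i$ have no common eigenvalue in $\Delta$. By \eqref{e:E} all eigenvalues in $\Delta$ are then simple. Each eigenvalue $s\in\Delta$ of $Q_i$, $1\le i\le d$, has an \emph{angle} $\theta$, defined by
\begin{equation}\label{e:angle}
e^{\ii\theta}=e_{i+1}(s)^*e_i(s)\quad (i<d),\qquad e^{\ii\theta}=e_1(s)^*F_se_d(s)\quad(i=d).
\end{equation}
It contributes the entry $(\Theta_s)_{i+1,i}=e^{\ii\theta}$, respectively $(\Theta_s)_{1,d}=e^{\ii\theta}z$. All other entries of $\Theta_s$ vanish. By Theorems \ref{t:A} and \ref{t:B}, the symbols with these band sets and multiplicities form a torus, with one free angle for each eigenvalue.

\subsubsection*{Maps into the sphere}
Take $d=2$ and $\kappa=1$ in Theorem \ref{t:B}. Then the VMO maps $\bu:\T\to\mathbb S^2$ correspond bijectively to the following choices:
\begin{enumerate}
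\item a set $\Sigma\subset(0,1)$ with no accumulation point in $(0,1)$;
\item one of the two ways to assign the components of $(0,1)\setminus\Sigma$ alternately to $\Omega_1$ and $\Omega_2$;
\item a finite Blaschke product $B_s$ for each $s\in\Sigma$, with $B_s(0)=0$ if $s$ is a left endpoint of $\Omega_2$.
\end{enumerate}
Put $v_s=1-2s$. Then \eqref{e:energy} reads $\sum_k|k||\wh\bu(k)|^2=\sum_s(1-v_s^2)\deg B_s$. Taking $B_s=z^{N(s)}$, we see that the eigenvalues of $T_P$ in $(0,1)$ can form any such set $\Sigma$, with any finite multiplicities $N(s)\ge1$.

For example, let $P=\psi\psi^*$ with $\psi=(\sqrt{1-s},\sqrt s\,B)^{\mathsf T}$, where $B$ is a finite Blaschke product. This is the map $\bu=(\sqrt{1-v_s^2}\,B,\,v_s)\in\C\times\R$, the periodic version of the traveling waves in \cite{LS}. Identify $\cH=\psi L^2$ with $L^2$. Then $Q_0=(1-s)\Pi+s\overline B\Pi B$, $p_1=\sqrt{1-s}$ and $p_2=\sqrt s\,\overline B$. This gives $\Omega_1=(s,1)$, $\Omega_2=(0,s)$ and $B_s=B$.

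\section{Proofs}

\subsection{Reconstruction of a chain}

\begin{prop}\label{p:chain}
Let $\Omega_1,\dots,\Omega_d$ be band sets, and let $Q_0$ be a discrete operator with eigenspaces $E_0(s)$. Suppose that for every $s\in\overline\Delta$ we are given a Hilbert space $E'(s)$ and a causal unitary operator
\[
W_s:E_0(s)\oplus\C^{\cI(s)}\to E'(s)\oplus\C^{\cO(s)} .
\]
Then there is exactly one choice of a chain starting at $Q_0$ with band sets $\Omega_i$, and of unitary operators $F_s:E_d(s)\to E'(s)$, such that $W_s=(F_s\oplus I)W_s^\circ$ for all $s\in\overline\Delta$.
\end{prop}

\begin{proof}
We use induction on $d$. For $d=0$ we must take $F_s=W_s$.

Let $d\ge1$. If $1\in\cO(s)$, then the first output in \eqref{e:sys} is $e_1(s)^*x_0$, so we are forced to take $e_1(s)=W_s^*\delta_1$. This is a unit vector. It lies in $E_0(s)$, because $W_s$ is causal and all inputs are larger than $1$. The measure $\rho_1^{\rm out}$ is purely atomic, so the only possible choice of $p_1$ is
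\begin{equation}\label{e:p1}
p_1=\sum_{s:\ 1\in\cO(s)}\rho_1^{\rm out}(\{s\})^{1/2}\,e_1(s).
\end{equation}
The spectral measure of this vector for $Q_0$ is $\rho_1^{\rm out}$. By Theorem \ref{t:Borg}(iii), the operator $Q_1=Q_0-\eps_1p_1p_1^*$ is discrete, and the first step has band set $\Omega_1$.

The first step of \eqref{e:sys} is a unitary operator
\[
w_s:E_0(s)\oplus\C^{\cI(s)}\to E_1(s)\oplus\C^{\cI(s)\setminus\{1\}}\oplus\C^{\cO(s)\cap\{1\}} .
\]
If $1\in\cO(s)$, then both $w_s$ and $W_s$ send $e_1(s)$ to $\delta_1$. So in all cases $W_sw_s^{-1}=W_s'\oplus I$, with a unitary
\[
W'_s:E_1(s)\oplus\C^{\cI(s)\setminus\{1\}}\to E'(s)\oplus\C^{\cO(s)\setminus\{1\}} .
\]
The lower right corner of $W_s'$ is a submatrix of that of $W_s$, so $W'_s$ is causal. What remains is the same problem for $Q_1$, $\Omega_2,\dots,\Omega_d$ and $W_s'$. It has a unique solution by the induction hypothesis.
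\end{proof}

\subsection{Asymptotic stability}
Let $(R,K,b,c)$ be a quadruple. The range of $R$ is dense, and $\|Kx\|^2+\|cx\|^2=\|Rx\|^2$. Hence there are unique contractions $T$ and $L$ such that
\[
K=TR,\qquad c=LR,\qquad T^*T+L^*L=I .
\]
The first identity in \eqref{e:quad} becomes
\begin{equation}\label{e:Lyap}
R^2-TR^2T^*=bb^* .
\end{equation}

\begin{lm}\label{l:stab}
If the chain of the quadruple is minimal, then $T^k\to0$ strongly.
\end{lm}

\begin{proof}
Recall that for a contraction $T$ and $|\alpha|=1$, the equations $Tx=\alpha x$ and $T^*x=\overline\alpha x$ are equivalent. We first show that they have no non-zero solution.

For any solution $x$, identity \eqref{e:Lyap} gives $\|b^*x\|^2=0$, and then $R^2x=\overline\alpha TR^2x$. So $\Ker(T-\alpha)$ is $R^2$-invariant. If it is non-zero, it contains a vector $x\ne0$ with $R^2x=sx$, $s>0$. Then $Kx=\alpha\sqrt s\,x$ and $\|cx\|^2=\|Rx\|^2-\|Kx\|^2=0$. Thus $x$ is orthogonal to all $p_i$ and $F_sx=\alpha x$, contrary to \eqref{e:min}.

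By \eqref{e:Lyap} the compact operators $Y_k=T^kR^2T^{*k}$ decrease. Their strong limit $Y$ satisfies $0\le Y\le R^2$, so it is compact, and $TYT^*=Y$. Suppose that $Y\neq0$. If $Yx=\|Y\|x\ne0$, then
\[
\|Y\|\,\|x\|^2=\la YT^*x,T^*x\ra\le\|Y\|\,\|T^*x\|^2\le\|Y\|\,\|x\|^2 .
\]
So $T^*$ maps the finite-dimensional space $\Ker(Y-\|Y\|)$ isometrically into itself, and has a unimodular eigenvalue. We have just excluded this, so $Y=0$.

The functions $x\mapsto\la Y_kx,x\ra$ are weakly continuous on the unit ball and decrease to zero. By Dini's theorem $\|T^kR\|^2=\|Y_k\|\to0$. Since $\Ran R$ is dense, the lemma follows.
\end{proof}

\begin{prop}\label{p:realH}
A quadruple with a minimal chain is unitarily equivalent to the quadruple \eqref{e:quadH} of exactly one compact block Hankel operator. The entries of this operator are
\begin{equation}\label{e:gamma}
\gamma_k=LT^kb .
\end{equation}
\end{prop}

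\begin{proof}
By Lemma \ref{l:stab} and the identity $T^*T+L^*L=I$, the map $\cV x=(LT^kx)_{k\ge0}$ is an isometry from $\cH$ to $H^2(\C^m)$. It satisfies
\begin{equation}\label{e:V}
S^*\cV R=\cV K,\qquad \iota^*\cV R=c .
\end{equation}
The chain of the adjoint quadruple $(R,K^*,c^*,b^*)$ is the reversed chain, closed by the maps $F_s^{-1}$, so it is minimal too. It gives an isometry $\wt\cV:\cH\to H^2(\C^n)$ with $S^*\wt\cV R=\wt\cV K^*$ and $\iota^*\wt\cV R=b^*$.

Put $\Gamma=\cV R\wt\cV^*$. Then
\begin{equation}\label{e:GS}
S^*\Gamma=\cV K\wt\cV^*=\Gamma S,\qquad \Gamma\iota=\cV b,\qquad \Gamma\Gamma^*=\cV R^2\cV^* .
\end{equation}
So $\Gamma$ is a compact block Hankel operator. By \eqref{e:V} and \eqref{e:GS}, $\cV$ carries the given quadruple to that of $\Gamma$. Note that the adjoint quadruple corresponds to $\Gamma^*$.

For the quadruple \eqref{e:quadH} we have $T=S^*|_\cH$ and $L=\iota^*|_\cH$, so $\gamma_k=\iota^*S^{*k}\Gamma\iota=LT^kb$. This expression is invariant under unitary equivalence, which proves \eqref{e:gamma} and the uniqueness.
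\end{proof}

\subsection{Proof of Theorem \ref{t:A}}
By Proposition \ref{p:realH}, it suffices to show that every datum belongs to a minimal closed chain with $E_n(0)=\{0\}$, and that this chain is unique up to unitary equivalence.

Consider first $s=0$. Since $\rho_\Omega(\{0\})=0$, we have $\cO(0)\subset[1,n]$ and $\cI(0)\subset[n+1,d]$. So $E_n(0)=\{0\}$ holds if and only if $W_0^\circ$ maps $E_0(0)$ onto $\C^{\cO(0)}$ and $\C^{\cI(0)}$ onto $E_d(0)$. This means that, after unitary identifications of $E_0(0)$ with $\C^{\cO(0)}$ and of $E_d(0)$ with $E'(0):=\C^{\cI(0)}$, the operator $W_0^\circ$ becomes the flip $W_0(x,\xi)=(\xi,x)$.

Now let a datum be given. For $s\in\Sigma$ let $W_s$ be a minimal unitary colligation with transfer function $\Theta_s$, and let $E_0(s)=E'(s)$ be its state space. For $s=0$ take the flip, and for all other $s$ take zero spaces. All these $W_s$ are causal. The operator $Q_0=\bigoplus_s sI_{E_0(s)}$ is compact, because $\Sigma$ is bounded and can accumulate only at $0$. Proposition \ref{p:chain} now gives the required closed chain.

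Take any other minimal closed chain with the same datum and with $E_n(0)=\{0\}$. By Section \ref{s:coll} and the discussion of $s=0$, its spaces $E_0(s)$ can be identified with ours in such a way that all $W_s$ coincide. By the uniqueness in Proposition \ref{p:chain}, the two closed chains then coincide. \qed

\subsection{Proof of Theorem \ref{t:B}}
Consider a chain with $\Delta=(0,1)$ and all $\eps_i=1$, together with a unitary operator $Z$ satisfying \eqref{e:Z}. Now $F_s=Z^{-1}|_{E_d(s)}$, $W_s$ and $A_s$ are defined for all $s\in[0,1]$.

By Theorem \ref{t:Borg}(i) we have $\cI(1)=\cO(0)=\varnothing$. Hence $A_1^*=Z|_{E_0(1)}$ is an isometry of $E_0(1)$, and $A_0=Z^{-1}|_{E_0(0)}$ is an isometry of $E_0(0)$. Call the triple $(Q_0,p,Z)$ \emph{pure} if its closed chain is minimal and these two isometries have no unitary parts. The triple of a loop is pure, because $E_0(1)\subset H^2(\C^d)$ and $E_0(0)\perp H^2(\C^d)$.

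\begin{prop}\label{p:realP}
A pure triple is unitarily equivalent to the triple of exactly one loop. This loop is given by
\begin{equation}\label{e:Phat}
\wh P(k)=p^*Z^{-k}p,\qquad k\in\Z .
\end{equation}
\end{prop}

\begin{proof}
We first show that $Z$ has no eigenvectors. If $Zx=\alpha x$, then \eqref{e:Z} gives $\|p^*x\|^2=0$, and then $Q_0x=\overline\alpha ZQ_0x$. So $\Ker(Z-\alpha)$ is $Q_0$-invariant and orthogonal to all $p_i$. If it is non-zero, it contains an eigenvector of $Q_0$. An eigenvalue in $(0,1)$ contradicts \eqref{e:min}. The eigenvalue $0$ or $1$ gives a unitary part of $A_0$ or $A_1^*$.

By \eqref{e:Z} the operators $Z^kQ_0Z^{-k}$ decrease in $k$. Let $Q_\pm$ be their strong limits as $k\to\pm\infty$. These limits commute with $Z$, and $0\le Q_+\le Q_0\le Q_-\le I$. For every $x$,
\[
\la(Q_\pm-Q_\pm^2)x,x\ra=\lim_{k\to\pm\infty}\la(Q_0-Q_0^2)Z^{-k}x,Z^{-k}x\ra .
\]
The operator $Q_0-Q_0^2$ is compact and $Z$ has no eigenvectors. By Wiener's theorem, the Ces\`aro means of the sequence on the right tend to zero. Hence $Q_\pm$ are projections.

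The subspaces $\Ran Q_+\subset E_0(1)$ and $\Ker Q_-\subset E_0(0)$ reduce $Z$, so they are trivial by purity. Thus $Q_+=0$ and $Q_-=I$. Telescoping \eqref{e:Z}, we get
\begin{equation}\label{e:frame}
\sum_{k\in\Z}Z^kpp^*Z^{-k}=I,\qquad \sum_{k\ge0}Z^kpp^*Z^{-k}=Q_0 .
\end{equation}

Therefore $\cV x=\sum_{k\in\Z}(p^*Z^{-k}x)z^k$ is an isometry into $L^2(\C^d)$, and
\[
\cV Z=z\cV,\qquad \cV^*\Pi\cV=Q_0,\qquad \cV^*\iota=p .
\]
The projection $\cV\cV^*$ commutes with multiplication by $z$. So it is multiplication by a projection-valued function $P$. The displayed identities show that $\cV$ carries our triple to the triple of $P$. Since $Q_0$ is discrete, $P$ is a loop.

Formula \eqref{e:Phat} clearly holds for the triple of any loop, and it gives the uniqueness.
\end{proof}

By the Wold decomposition, $A_1^*$ and $A_0$ have no unitary parts if and only if, after unitary changes of $E_0(1)$ and $E_0(0)$,
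\begin{equation}\label{e:ends}
\begin{aligned}
E_0(1)&=H^2(\C^{\cO(1)}),& W_1x&=(S^*x,\iota^*x),\\
E_0(0)&=H^2(\C^{\cI(0)}),& W_0(x,\xi)&=Sx+\iota\xi .
\end{aligned}
\end{equation}

Given a datum, define $W_s$ for $s\in(0,1)$ as in the proof of Theorem \ref{t:A}, and define $W_0,W_1$ by \eqref{e:ends}. Apply Proposition \ref{p:chain} with $Q_0=\bigoplus_s sI_{E_0(s)}$ and $E'(s)=E_0(s)$, and put $Z^{-1}=\bigoplus_{s\in[0,1]}F_s$. The result is a pure triple with the given datum.

Any other pure triple with this datum has the same operators $W_s$, up to unitary changes of the spaces $E_0(s)$. By Proposition \ref{p:chain} it is unitarily equivalent to ours. Proposition \ref{p:realP} completes the proof. \qed

\subsection{Proof of Corollary \ref{c:sv}}
Let $\nu_i(t)$ be the number of terms of $\lambda^i$ exceeding $t>0$. The interlacing conditions say that each $\eps_i(\nu_{i-1}-\nu_i)$ takes only the values $0$ and $1$.

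For the chain of a Hankel operator we have
\begin{equation}\label{e:count}
\nu_{i-1}-\nu_i=\eps_i\1_{\Omega_i}\quad\text{a.e.}
\end{equation}
Indeed, by \eqref{e:E} both sides have the same jumps, and both vanish for large $t$. If $s>0$ has the same multiplicity for all $i$, then $s\notin\Sigma$, so this multiplicity is zero. Thus the conditions are necessary.

Conversely, define the band sets by \eqref{e:count}. For $s\in\Sigma$ let $N_i$ be the multiplicity of $s$ in $\lambda^i$. Consider the system with state spaces $\C^{N_0},\dots,\C^{N_d}=\C^{N_0}$, in which an input step appends $\xi_i$ as the last coordinate, and an output step removes the first coordinate and calls it $\eta_i$. This gives a causal unitary colligation. Its corner $A$ shifts the coordinates by $|\cO(s)|\ge1$ places, so it is nilpotent. Let $\Theta_s$ be the transfer function; then $\deg\det\Theta_s=N_0$. By \eqref{e:mult}, the operator given by Theorem \ref{t:A} has the required singular values. \qed

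\subsection{The trivial kernel condition}
We prove Proposition \ref{p:ker}. By \eqref{e:GS},
\[
\Gamma(\iota a+Sy)=\cV(ba+K\wt\cV^*y).
\]
Here $\wt\cV^*$ is onto and $\Ker\wt\cV^*=\Ker\Gamma$. So if $\Gamma$ is injective, then the row $(K,b)$ is injective. Conversely, if $(K,b)$ is injective, then $\Ker\Gamma\subset S\Ker\Gamma$, and therefore $\Ker\Gamma=\{0\}$.

The row $(K,b)$ is injective if and only if $K$ is injective and, for all $i\le n$,
\[
p_i\notin\Ran(K,p_1,\dots,p_{i-1})=\Ran Q_{i-1}^{1/2}.
\]
The first condition means that $\cI(0)=\varnothing$, that is, $\rho'_{\Omega_i}(\{0\})=0$ for all $i>n$. The second means that $\int t^{-1}\dd\rho'_{\Omega_i}(t)=\infty$ for all $i\le n$.

By \eqref{e:rho}, for $r>0$,
\[
1+\int\frac{\dd\rho'_\Omega(t)}{t+r}=\exp\int_\Omega\frac{\dd t}{t+r}
=\frac{1+r}r\exp\Bigl(\int_{\Omega\setminus(0,1)}\frac{\dd t}{t+r}-\int_{(0,1)\setminus\Omega}\frac{\dd t}{t+r}\Bigr).
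\]
Letting $r\to0$ in the first equality gives the condition for $i\le n$. Multiplying by $r$ and then letting $r\to0$ gives the condition for $i>n$. \qed

\section{The Hamiltonian flows}\label{s:flows}

\subsection{Setup}
We understand \eqref{e:Sz} and \eqref{e:HWM} as equations for the Fourier coefficients. The $k$th coefficient of $[P,|D|P]$ is
\begin{equation}\label{e:weak}
\sum_{a\in\Z}\bigl(|k-a|-|a|\bigr)\wh P(a)\wh P(k-a),
\end{equation}
and this series converges absolutely for every $P\in L^2$. The VMO topologies are given by the norms $\|\Gamma\|$ and $\|\wh P(0)\|+\|\Gamma_P\|$. Replacing the operator norm by $\|\cdot\|_2$ gives the $H^{1/2}$ topologies.

The symplectic forms are
\[
\omega(U',U'')=2\im\int_\T\tr (U'^*U''),\qquad \omega(P',P'')=-\ii\int_\T\tr\bigl(P[P',P'']\bigr).
\]
Gradients are defined by $\dd h=2\re\int_\T\tr((\nabla h)^*\dd U)$ and $\dd h=\int_\T\tr(\nabla h\,\dd P)$. The Hamiltonian vector field $X$ of $h$ is defined by $\omega(X,\cdot)=\dd h$. It corresponds to the equations
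\begin{equation}\label{e:Ham}
\ii\,\partial_tU=\nabla h,\qquad \ii\,\partial_tP=[\nabla h,P].
\end{equation}

Let $1\le i\le d$ and $\alpha:\overline\Delta\to\T$. The \emph{twist at $i$ by $\alpha$} keeps the band sets of a datum and changes the inner functions by the rule
\begin{equation}\label{e:twist}
(\Theta_s)_{jl}(z)\ \longmapsto\ \overline{\alpha(s)}^{\,\1_{j>i}-\1_{l>i}}\,(\Theta_s)_{jl}\bigl(\overline{\alpha(s)}z\bigr).
\end{equation}
The result is again a spectral datum, and all twists commute. By Theorems \ref{t:A} and \ref{t:B} they act on symbols. On a simple datum, the twist subtracts $\arg\alpha(s)$ from the angle of each eigenvalue $s$ of $Q_i$ and changes nothing else.

Call a datum \emph{regular} if it is simple, $\Sigma=\{s_1,\dots,s_N\}$ is finite, and each $s_r$ is an eigenvalue of only one of $Q_1,\dots,Q_d$. Let $\theta_r$ be the angle of $s_r$. If we move the points $s_r$ slightly and change the angles arbitrarily, we again get regular data.

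\subsection{Results}

\begin{thm}\label{t:flow}
\begin{enumerate}
\item Let $U(0)\in\mathrm{VMOA}$. Let $U(t)$ be the symbol with the same band sets and with the inner functions
\[
e^{-\ii ts(\1_{j>n}-\1_{l>n})}\,(\Theta_s)_{jl}(z).
\]
Then $U(t)$ solves the matrix Szeg\H{o} equation \eqref{e:Sz}.
\item Let $P(0)$ be a loop. Let $P(t)$ be the loop with the same band sets and with the inner functions
\[
\Theta_s(e^{\ii v_st}z),\qquad v_s=1-2s .
\]
Then $P(t)$ solves the half-wave maps equation \eqref{e:HWM}.
\end{enumerate}
Both flows are jointly continuous in $\mathrm{VMO}$, and all their trajectories are almost periodic in $\mathrm{VMO}$. The same holds in $H^{1/2}$ for data in $H^{1/2}$.
\end{thm}

\begin{thm}\label{t:AA}
The following statements hold both for Hankel operators and for loops.
\begin{enumerate}
\item Let $f\in C_c^\infty(\Delta)$ be real, and let $h=\tr f(Q_i)$. Then the twists at $i$ by $e^{\ii tf'}$, $t\in\R$, form a flow that solves \eqref{e:Ham}.
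\item Near a regular datum the symbol depends smoothly on $(s_r,\theta_r)_{r=1}^N$, and the pull-back of $\omega$ is $\sum_r\dd s_r\wedge\dd\theta_r$.
\end{enumerate}
\end{thm}

Theorem \ref{t:flow} describes all time-periodic trajectories. Here is one consequence.

\begin{cor}\label{c:per}
Let $\tau>0$. If $\tau/2\pi$ is rational, then every $\tau$-periodic trajectory of the half-wave maps flow in $H^{1/2}$ consists of rational functions. If $\tau/2\pi$ is irrational, then there is a $\tau$-periodic trajectory in $H^{1/2}(\T;\mathbb S^2)$ that is not rational.
\end{cor}

\subsection{Proofs}

\subsubsection{Twists of chains}
Take the closed chain of a Hankel operator or of a loop, and let $V=\alpha(Q_i)$. Replace $p_j$ by $Vp_j$ for $j>i$, and replace $F_s$ by $F_sV^*$. Thus $K$ becomes $KV^*$ in the Hankel case, and $Z$ becomes $VZ$ in the case of loops. The operators $Q_j$, $j\ge i$, become $VQ_jV^*$. So the band sets and all multiplicities are unchanged.

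The effect on $W_s$ is that the state $x_i$ in \eqref{e:sys} is multiplied by $\overline{\alpha(s)}$. In particular $A_s$ becomes $\overline{\alpha(s)}A_s$, so minimality and purity are preserved.

The coefficient of $z^k$ in $(\Theta_s)_{jl}$ describes a signal that enters at step $l$, passes $k$ times through $F_s$, and leaves at step $j$. This signal visits the state $x_i$ exactly $k+\1_{j>i}-\1_{l>i}$ times. Hence the new chain has the datum \eqref{e:twist}. We can therefore compute twisted symbols by applying \eqref{e:gamma} and \eqref{e:Phat} to the new chain.

\subsubsection{Proof of Theorem \ref{t:flow}}
Both flows are groups, so it suffices to verify the equations at $t=0$.

(i) Twist at $d$ by $\overline\alpha$ and at $n$ by $\alpha$. Then $T$ becomes $\alpha(KK^*)T\overline\alpha(R^2)$ and $L$ becomes $L\overline\alpha(R^2)$. Write $\Gamma_1=\Gamma S$. By \eqref{e:gamma} the new entries are
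\begin{equation}\label{e:explSz}
\gamma_k^\alpha=\iota^*\,\overline\alpha(\Gamma\Gamma^*)\bigl(\alpha(\Gamma_1\Gamma_1^*)\,S^*\,\overline\alpha(\Gamma\Gamma^*)\bigr)^k\,\Gamma\iota .
\end{equation}
The flow corresponds to $\alpha(s)=e^{\ii ts}$. Differentiating at $t=0$, we get
\[
\ii\dot\gamma_k=\sum_{j+l=k}(\Gamma\Gamma^*\Gamma)_{jl}-\sum_{j+l=k-1}(\Gamma_1\Gamma_1^*\Gamma_1)_{jl}.
\]
Let $U$ be a polynomial. A product $\gamma_x\gamma_y^*\gamma_w$ with $x-y+w=k$ occurs $1+\min(k,x,y,w)$ times in the first sum and $\min(k,x,y,w)$ times in the second. So the right side is the $k$th coefficient of $UU^*U$. This identity extends to VMOA by density of polynomials, since $\mathrm{BMO}\subset L^3$.

(ii) Twist at $d$ by $\alpha$. Then $Z$ becomes $\alpha(Q_d)Z=Z\alpha(Q_0)$. So for $k\ge0$,
\begin{equation}\label{e:explHW}
\wh{P^\alpha}(k)=p^*\bigl(\overline\alpha(Q_0)Z^{-1}\bigr)^kp=\iota^*\bigl(\overline\alpha(T_P)S^*\bigr)^kT_P\,\iota .
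\end{equation}
The second equality holds because $\Pi Q_0=T_P\Pi$ and $\Pi Z^{-1}=S^*\Pi$ on $\cH$. The flow corresponds to $\alpha(s)=e^{\ii t(2s-1)}$. Using \eqref{e:frame}, we get at $t=0$
\[
\ii\,\partial_t\wh P(k)=\sum_{j=0}^{k-1}p^*Z^{-j}(2Q_0-I)Z^{j-k}p
=\sum_{a\in\Z}\ \sum_{j=0}^{k-1}(2\cdot\1_{a\le j}-1)\,\wh P(a)\wh P(k-a).
\]
Since $2\cdot\1_{a\le j}-1=|j+1-a|-|j-a|$, the right side equals \eqref{e:weak}. The case $k<0$ follows by taking adjoints.

For the continuity statements we use a standard fact. \emph{If compact operators $\Gamma_\nu$ converge weakly to a compact operator $\Gamma$, and each singular value $s_k(\Gamma_\nu)$ tends to $s_k(\Gamma)$, then $\|\Gamma_\nu-\Gamma\|\to0$.} To see this, let $x_1,\dots,x_M$ be the first $M$ Schmidt vectors of $\Gamma$. Ky Fan's inequality
\[
\sum_{k\le M}\|\Gamma_\nu x_k\|^2\le\sum_{k\le M}s_k(\Gamma_\nu)^2
\]
shows that $\Gamma_\nu x_k\to\Gamma x_k$ in norm. The same inequality with one more unit vector bounds the norm of $\Gamma_\nu$ on $\{x_1,\dots,x_M\}^\perp$ by $s_{M+1}(\Gamma)+o(1)$. So $\limsup\|\Gamma_\nu-\Gamma\|\le2s_{M+1}(\Gamma)$ for every $M$, which proves the fact. If in addition $\|\Gamma_\nu\|_2\to\|\Gamma\|_2<\infty$, the convergence also holds in the Hilbert--Schmidt norm.

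By \eqref{e:explSz} and \eqref{e:explHW}, each Fourier coefficient of the solution is jointly continuous in $t$ and the initial symbol. For loops we use here that convergence in $L^2$ implies strong convergence of the operators $T_P$. The flows preserve the singular values of $\Gamma$ and $\Gamma_P$. So the fact above gives joint continuity in both topologies.

Finally, fix the initial symbol, and let $\alpha$ run over the compact group $\T^\Sigma$, with $\alpha=1$ off $\Sigma$. The operators in \eqref{e:explSz} and \eqref{e:explHW} are strongly continuous in $\alpha$. By the same fact, the twisted symbol is continuous in $\alpha$. A trajectory is the composition of this map with a continuous homomorphism $\R\to\T^\Sigma$, so it is almost periodic. \qed

\subsubsection{Proof of Theorem \ref{t:AA}\textup{(i)}}
Put $g=f'$ and $V=e^{\ii tg(Q_i)}$. Again it suffices to consider $t=0$.

\emph{Hankel operators.} Let $i\ge n$ first. Let $\pi$ be the projection in $H^2(\C^m)$ that annihilates the first $i-n$ scalar coordinates, so that $Q_i=R\pi R$. Put $Y=g(\pi\Gamma\Gamma^*\pi)$. The twist keeps $R$ and $b$, and replaces $K$ and $c$ by $S^*M$ and $\iota^*M$, where
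\[
M=(I-\pi)R+\pi RV^*=e^{-\ii tY}R .
\]
By \eqref{e:gamma}, $\gamma_k(t)=\iota^*e^{-\ii tY}(S^*e^{-\ii tY})^k\Gamma\iota$. Therefore
\[
\ii\dot\gamma_k=\sum_{j+l=k}(Y\Gamma)_{jl}.
\]
On the other hand $h=\tr f(\pi\Gamma\Gamma^*\pi)$, so $\dd h=2\re\tr((Y\Gamma)^*\dd\Gamma)$. Hence the sum above is the $k$th coefficient of $\nabla h$.

Now let $i<n$. Apply the unitary $V^*$ to the whole twisted chain. The net change is that $K$ becomes $V^*K$ and $p_j$ becomes $V^*p_j$ for $j\le i$. For the adjoint quadruple this is a twist of the kind just considered, with $-t$ in place of $t$. Taking adjoints gives \eqref{e:Ham}.

\emph{Loops.} Extend $\delta_1,\dots,\delta_d$ to an orthonormal basis of $L^2(\C^d)$ by $\delta_{j+d}=z\delta_j$. Let $\Pi_l$ be the projection onto the span of the $\delta_j$ with $j>l$. For all integer indices put $p_j=P\delta_j$ and $Q_l=P\Pi_l|_\cH$. Then $p_{j+d}=Zp_j$ and $Q_{l+d}=ZQ_lZ^{-1}$, and the matrix entries of $P$ are $P_{jj'}=p_j^*p_{j'}$.

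For $j\ge1$ the twist replaces $p_j$ by $\bigl(\prod_le^{\ii tg(Q_l)}\bigr)p_j$. The product is taken in increasing order over all $l\equiv i\pmod d$ with $1\le l<j$. Hence
\[
\dot P_{jj'}=\ii\sum_{l\equiv i}(\1_{j'>l}-\1_{j>l})\,p_j^*g(Q_l)p_{j'}
=\ii\sum_{l\equiv i}\bigl[g(P\Pi_lP),\Pi_l\bigr]_{jj'}=\ii\sum_{l\equiv i}[P,Y_l]_{jj'},
\]
where $Y_l=g(\Pi_lP\Pi_l)$. In the last step we used $g(P\Pi_lP)\Pi_l=PY_l$.

The operator $Y_i$ is a finite sum $\sum_r a_ry_ry_r^*$ with real $a_r$, and $Y_{i+kd}=z^kY_iz^{-k}$. For any $x,y\in L^2(\C^d)$, the sum $\sum_kz^kxy^*z^{-k}$ converges entrywise to the matrix of multiplication by $x(z)y(z)^*$. So
\[
\ii\dot P=[G,P],\qquad G(z)=\sum_ra_r\,y_r(z)y_r(z)^* .
\]
Finally $h=\tr f(\Pi_iP\Pi_i)$, so $\dd h=\tr(Y_i\,\dd P)=\int_\T\tr(G\,\dd P)$. Thus $G=\nabla h$. \qed

\subsubsection{Proof of Theorem \ref{t:AA}\textup{(ii)}}
As the parameters vary, we can keep fixed the space $\cH$, the eigenspaces of $Q_0$, the output vectors $e_1(s)$, and the output vectors at the endpoints of $\Delta$. The masses of the atoms are residues of the rational functions $\Phi_{\Omega_i}^{\pm1}$, up to sign, so they are smooth and positive.

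Suppose that $p_1,\dots,p_i$ depend smoothly on the parameters. Then so do the vectors $e_i(s)$ for the eigenvalues $s\in\Delta$ of $Q_i$, since these eigenvalues are simple and isolated. By \eqref{e:angle}, $e_{i+1}(s)=e^{-\ii\theta}e_i(s)$. So $p_{i+1}$ is smooth, by the analogue of \eqref{e:p1}. By induction all $p_i$ are smooth, and so is the finite rank operator
\[
F=\sum_{s\in\Delta}F_s\pr_{E_d(s)}=\sum e^{\ii\theta}e_1(s)e_d(s)^* .
\]

In the Hankel case $\cH$ is finite-dimensional and $K=\sum s^{1/2}e^{\ii\theta}e_1(s)e_d(s)^*$. So $T$, $L$ and $b$ are smooth. The spectral radius of $T$ is less than $1$ by Lemma \ref{l:stab}. Hence \eqref{e:gamma} shows that $U$ depends smoothly on the parameters, as an element of $C^\infty(\T)$.

In the case of loops, the vectors $p_i$ lie in the finite-dimensional space $\cM=E_d(1)^\perp\ominus E_0(0)$. This space is the difference of two $Z^{-1}$-invariant subspaces, and $F|_\cM$ is the compression of $Z^{-1}$ to it. So $F^k|_\cM=\pr_\cM Z^{-k}|_\cM\to0$, and $\wh P(k)=p^*F^kp$ for $k\ge0$. Smoothness follows as before.

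Choose $f$ with $f(s)=s$ near $s_r$ and $f=0$ near the other points of $\Sigma$. Part (i) gives $\omega(-\partial/\partial\theta_r,\cdot)=\dd s_r$. Therefore the closed form
\[
\beta=\omega-\sum_r\dd s_r\wedge\dd\theta_r
\]
contains only the terms $\dd s_r\wedge\dd s_{r'}$, and its coefficients do not depend on the angles.

When all angles vanish, the whole construction takes place in a real Hilbert space. So the symbols have real Fourier coefficients. On such symbols the integrals in the definition of $\omega$ are real, and $\omega$ vanishes. Hence $\beta=0$. \qed

\subsubsection{Proof of Corollary \ref{c:per}}
By Theorems \ref{t:B} and \ref{t:flow}, a trajectory is $\tau$-periodic if and only if $\Theta_s(e^{\ii v_s\tau}z)=\Theta_s(z)$ for all $s\in\Sigma$.

Suppose that this holds, and let $N_s=\deg\det\Theta_s\ge1$. The rotation permutes the $N_s$ solutions of $\det\Theta_s=1$ on $\T$. Taking their product, we get $N_sv_s\tau\in2\pi\Z$. If $\tau=2\pi a/a'$ with positive integers $a,a'$, it follows that $N_s(1-|v_s|)\ge1/a$. Then $4s(1-s)N_s\ge1/a$. By \eqref{e:energy} there are only finitely many such $s$. So $\Gamma_P$ has finite rank, and $P$ is rational.

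If $\tau/2\pi$ is irrational, choose positive integers $N_r,j_r$ with $0<N_r-2\pi j_r/\tau<2^{-r}$. The numbers $v_r=2\pi j_r/(\tau N_r)<1$ tend to $1$, and we may assume that they are distinct. In the description of Section \ref{s:simple}, take the points $s_r=(1-v_r)/2$ and the Blaschke products $z^{N_r}$. The resulting trajectory is $\tau$-periodic. It has finite energy by \eqref{e:energy}, and $\Gamma_P$ has infinite rank. \qed

\section{Relation to previous work}

\subsection{The scalar case}
For $m=n=1$ we have $\Omega_1=\Omega_2=\bigcup_k(\mu_k,\lambda_k)$. At $\lambda_k$ the input is $1$ and the output is $2$, so $\Theta_{\lambda_k}$ is an arbitrary finite Blaschke product. At $\mu_k>0$ the order is reversed, and causality means that $\Theta_{\mu_k}(0)=0$. Up to normalization, these are the data of G\'erard and Grellier \cite{GG17}. Proposition \ref{p:ker} reduces to the known condition, see \cite{LT}. The scalar action--angle variables were found in \cite{GG12}.

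Realizing the data by an asymptotically stable contraction, as in Proposition \ref{p:realH}, is the method of \cite{MPT} and \cite{LT}. Liang and Treil prove the stability by intertwining with a completely non-unitary contraction. Lemma \ref{l:stab} uses instead a Lyapunov argument, of the kind familiar for finite-dimensional balanced realizations \cite{PS}.

\subsection{The two equations}
Sun \cite{Sun} found Lax pairs and an explicit formula for \eqref{e:Sz}, and proved global well-posedness in $H^{1/2}$. Gu, Li and Ma \cite{GLM} extended the flow to $H^2$.

G\'erard and Lenzmann found the Lax pair for half-wave maps \cite{GL18}. In \cite{GL26} they constructed the flow on $H^{1/2}$ and proved its almost periodicity, using an explicit formula and a stability principle. The Lax operator there is, up to sign, the Toeplitz operator $2T_P-I$.

For exponential $\alpha$, \eqref{e:explSz} and \eqref{e:explHW} are forms of these explicit formulas, so on $H^{1/2}$ our flows are the known ones. Those results start from a given symbol. Theorems \ref{t:A}, \ref{t:B} and \ref{t:AA} add a complete set of spectral data, a description of its range, and canonical coordinates. To our knowledge none of these was available for either equation. Theorem \ref{t:flow} also extends the half-wave maps flow to VMO loops of infinite energy. We make no claim about uniqueness among all weak solutions.

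\subsection{Other sources}
For Hermitian matrices, using the spectra of successive truncations as actions is the idea of the Gelfand--Tsetlin system of Guillemin and Sternberg \cite{GS}. In our setting the sequence of truncations returns to its starting point, and this return produces the inner functions $\Theta_s$. The limits $Q_\pm$ in Proposition \ref{p:realP} are the symbols used in the theory of semi-hyponormal operators \cite{Xia}.

\section{Appendix: Proof of the abstract Borg theorem}

We use the exponential representation of Herglotz functions \cite{AD}. The cases $\Omega=\varnothing$ and $p=0$ are trivial, and we exclude them.

(i) For $\im\zeta>0$ the imaginary part of $\int_\Omega(\zeta-t)^{-1}\dd t$ lies in $(-\pi,0)$. So $1-\Phi_\Omega$ and $1/\Phi_\Omega-1$ are Herglotz functions. Both equal $-|\Omega|/\zeta+O(\zeta^{-2})$ at infinity. This gives \eqref{e:rho}, with unique positive measures of mass $|\Omega|$.

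Since $\sum_k(\lambda_k-\mu_k)<\infty$, the product $\Phi_\Omega$ is meromorphic in $\C\setminus\partial\Delta$ and real on the real axis. In this domain its poles are the points $\lambda_k$ and its zeros are the points $\mu_k$. By the Stieltjes inversion formula, the measures have the stated atoms in $\Delta$, and any remaining mass sits on $\partial\Delta$.

The function $\Phi_\Omega$ is bounded on $(-\infty,0)$, so $\rho_\Omega(\{0\})=0$. If $\Delta=(0,1)$, then $1/\Phi_\Omega$ is bounded on $(1,\infty)$, so $\rho'_\Omega(\{1\})=0$.

(ii) Put $\Phi(\zeta)=1+p^*(\zeta-Q)^{-1}p$. The resolvent identity gives
\begin{equation}\label{e:AK}
1/\Phi(\zeta)=1-p^*(\zeta-Q')^{-1}p .
\end{equation}
So $\Phi$ is meromorphic in $\C\setminus\partial\Delta$ and has no zeros or poles outside $\overline\Delta$. Since $\Phi(\infty)=1$, it is positive on $\R\setminus\overline\Delta$. Its poles in $\Delta$ are simple, and $\Phi'<0$ between them, so its zeros are simple too. Hence $\Omega=\{t\in\Delta:\Phi(t)<0\}$ is a band set.

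The function $-\log\Phi$ is Herglotz and vanishes at infinity. Its imaginary part is bounded, with boundary values $\pi\1_\Omega$ a.e. Therefore $\Phi=\Phi_\Omega$. Comparing with \eqref{e:rho} identifies both spectral measures. The set $\Omega$ is unique because it is the set where $\Phi_\Omega<0$.

(iii) By \eqref{e:rho} and \eqref{e:AK}, the second spectral measure is the other one of $\rho_\Omega$, $\rho'_\Omega$. So, by (i), the second operator is discrete on the cyclic subspace of $p$. On the orthogonal complement the two operators coincide. \qed

\begin{thebibliography}{99}

\bibitem{AD} N.~Aronszajn and W.~F.~Donoghue, \emph{On exponential representations of analytic functions in the upper half-plane with positive imaginary part}, J. Analyse Math. \textbf{5} (1956/57).

\bibitem{Br} M.~S.~Brodskii, \emph{Unitary operator colligations and their characteristic functions}, Russian Math. Surveys \textbf{33} (1978), no.~4.

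\bibitem{GG12} P.~G\'erard and S.~Grellier, \emph{Invariant tori for the cubic Szeg\H{o} equation}, Invent. Math. \textbf{187} (2012).

\bibitem{GG17} P.~G\'erard and S.~Grellier, \emph{The cubic Szeg\H{o} equation and Hankel operators}, Ast\'erisque \textbf{389} (2017).

\bibitem{GL18} P.~G\'erard and E.~Lenzmann, \emph{A Lax pair structure for the half-wave maps equation}, Lett. Math. Phys. \textbf{108} (2018).

\bibitem{GL26} P.~G\'erard and E.~Lenzmann, \emph{The half-wave maps equation on $\T$: global well-posedness in $H^{1/2}$ and almost periodicity}, arXiv:2602.20895.

\bibitem{GPT} P.~G\'erard, A.~Pushnitski and S.~Treil, \emph{An inverse spectral problem for non-compact Hankel operators with simple spectrum}, arXiv:2211.00965.

\bibitem{GLM} C.~Gu, M.~Li and P.~Ma, \emph{An $H^2$ extension for the flow of the cubic matrix Szeg\H{o} equation via unbounded Hankel operators}, arXiv:2611.36089.

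\bibitem{GS} V.~Guillemin and S.~Sternberg, \emph{The Gelfand--Cetlin system and quantization of the complex flag manifolds}, J. Funct. Anal. \textbf{52} (1983).

\bibitem{KP} S.~V.~Khrushchev and V.~V.~Peller, \emph{Moduli of Hankel operators, past and future}, in: Linear and Complex Analysis Problem Book, Lecture Notes in Math. \textbf{1043}, Springer, 1984.

\bibitem{LS} E.~Lenzmann and A.~Schikorra, \emph{On energy-critical half-wave maps into $\mathbb S^2$}, Invent. Math. \textbf{213} (2018).

\bibitem{LT} Z.~Liang and S.~Treil, \emph{A dynamical system approach to the inverse spectral problem for Hankel operators: the general case}, arXiv preprint, April 2022.

\bibitem{MPT} A.~V.~Megretskii, V.~V.~Peller and S.~R.~Treil, \emph{The inverse spectral problem for self-adjoint Hankel operators}, Acta Math. \textbf{174} (1995).

\bibitem{Pe} V.~V.~Peller, \emph{Hankel Operators and Their Applications}, Springer, 2003.

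\bibitem{PS} L.~Pernebo and L.~M.~Silverman, \emph{Model reduction via balanced state space representations}, IEEE Trans. Automat. Control \textbf{27} (1982).

\bibitem{Sun} R.~Sun, \emph{The matrix Szeg\H{o} equation}, arXiv preprint, 2023.

\bibitem{SNF} B.~Sz.-Nagy, C.~Foias, H.~Bercovici and L.~K\'erchy, \emph{Harmonic Analysis of Operators on Hilbert Space}, 2nd ed., Springer, 2010.

\bibitem{Tr} S.~R.~Treil, \emph{An inverse spectral problem for the modulus of the Hankel operator, and balanced realizations}, Leningrad Math. J. \textbf{2} (1991).

\bibitem{Xia} D.~Xia, \emph{Spectral Theory of Hyponormal Operators}, Birkh\"auser, 1983.

\bibitem{ZS} T.~Zhou and M.~Stone, \emph{Solitons in a continuous classical Haldane--Shastry spin chain}, Phys. Lett. A \textbf{379} (2015).

\end{thebibliography}

\end{document}
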